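\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\amp}{\operatorname{amp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title{Estimation of the Number of Components of Multivariate\\
Finite Mixture Models near the Identification Threshold}
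\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of the number $M$ of components of a mixture in which $K$ variables, each recorded in $q$ categories, are independent given a latent class. Estimators based on the rank of an operator need two groups of variables with linearly independent component distributions, and cannot count beyond $q^{K/2}$. The model, however, is generically identified up to $M=q^{(1-o(1))K}$. We close this gap in the exponent. For every $\varepsilon>0$ we construct an estimator that recovers $M$ exactly when $M\le q^{(1-\varepsilon)K}$, from a sample size and a number of operations that are polynomial in the size $q^K$ of the contingency table. It also recovers the weights and the components. The guarantee holds with high probability in the smoothed model, where arbitrary components receive small independent perturbations, and the exponent one cannot be exceeded. The estimator is a randomized greedy search. The proof shows that the search is nearly independent of each component until the moment it finds that component.
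\end{abstract}

\section{Introduction}

The number of latent types is usually the first thing that has to be learned about a finite mixture model. We consider an i.i.d.\ sample of a vector $X=(X^1,\dots,X^K)$ whose coordinates take values in $[q]=\{1,\dots,q\}$ and are independent given a latent class $\Theta\in[M]$:
\begin{equation}\label{mix}
P(X=x)=\sum_{m=1}^M\pi_m\prod_{k=1}^K\theta_m^k(x_k).
\end{equation}
Here $\theta_m^k$ is the distribution of $X^k$ in class $m$. This is the latent class model. It is also what a non-parametric mixture of product distributions \cite{HZ} becomes when each variable is recorded in $q$ cells.

Allman, Matias and Rhodes \cite{AMR} used Kruskal's theorem \cite{Kr} to show that \eqref{mix} is generically identified when $K\ge2\lceil\log_qM\rceil+1$, that is, for $M$ up to about $q^{K/2}$. Algebraic geometry has since shown that the true threshold is near the parameter count $q^K/(K(q-1)+1)$; see \cite{CGG,BCO}. For binary variables, for example, generic identification holds up to a constant multiple of $2^K/(K+1)$. These results do not provide a feasible estimator, nor do they say how large the sample must be.

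The paper closest in purpose to this one is Kwon and Mbakop \cite{KM}, which builds on Kasahara and Shimotsu \cite{KS}. They split the variables into two groups and estimate the rank of the operator defined by the joint distribution of the groups. The rank equals $M$ when the component distributions are linearly independent on \emph{both} groups. This forces $M\le q^{\lfloor K/2\rfloor}$, and beyond that point their estimator converges to a strict lower bound on $M$. With twenty binary items, for instance, no such estimator can report more than $1024$ classes, while the parameter count is about $50{,}000$.

The same square root limits the algorithms for tensor decomposition. Applied to \eqref{mix}, the smoothed algorithm of Bhaskara, Charikar, Moitra and Vijayaraghavan \cite{BCMV}, the generic algorithms of \cite{JLV,KMW}, and the recent algorithmic version of Kruskal's theorem \cite{Si} have guarantees for $M$ at most of order $q^{K/2}$. Whether efficient algorithms can reach the uniqueness threshold was posed as an open problem in \cite{BCMVopen}. For random tensors of fixed order and growing side length, the square root of the number of entries is attained in low orders \cite{MSS}, there is evidence that it is a computational barrier \cite{We}, and it has been passed at a superpolynomial cost \cite{Beyond}. The general algorithms for mixtures of product distributions \cite{FOS,CM,GJMRS} take time at least exponential in $M$.

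We show that, for a fixed number of categories, the square root is not a barrier. Theorem \ref{main} gives an estimator that finds $M$ exactly for $M\le q^{(1-\varepsilon)K}$, with polynomial sample size and running time. To our knowledge it is the first such guarantee with an exponent above $1/2$. It has three further features. First, the exponent is optimal: $(1+\varepsilon)\log_qM$ variables suffice to count $M$ classes, linear independence requires $2\log_qM$, and fewer than $\log_qM$ cannot support $M$ classes. Secondly, the components may be clustered and the weights very unequal. We assume only that the weights are not too small and that the components have been slightly perturbed, in the sense of smoothed analysis \cite{ST,BV}. Thirdly, the estimator returns all the parameters of \eqref{mix}. It therefore answers the question of \cite{BCMVopen}, in the exponent, for smoothed probability tensors of bounded side length. The result is theoretical: the degree of the polynomial is large and grows as $\varepsilon\to0$.

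Several ingredients have well-known ancestors. The bound on the length of the search is the usual analysis of the orthogonal greedy algorithm \cite{DT}. Randomizing a selection to make it insensitive to one input comes from differential privacy \cite{MT}, and using this insensitivity to reuse data comes from adaptive data analysis \cite{DFHPRR}. The final pruning is a reverse deletion, as in \cite{GW}. Randomness in the signal is used to overcome an ill-conditioned design, for sparse regression, in \cite{CMS}. What is specific to our argument is that the protected input is an entire latent class, and that it is protected only until it has been found.

Section \ref{secM} presents the model and its relation to the approach of Kwon and Mbakop. Section \ref{secE} states the main theorem and constructs the estimator. Section \ref{secC} concludes, and Section \ref{secP} contains the proofs.

\medskip\noindent\textbf{Notation.}
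We write $|\cdot|$ for the Euclidean or Frobenius norm, $|\cdot|_1$ for the $\ell_1$ norm, and $\#$ for cardinality. The probability simplex in $\RR^q$ is $\Delta$, and $e_1,\dots,e_q$ are its vertices. For a subspace $W$, $P_W^\perp$ is the orthogonal projection onto $W^\perp$, and $\dist(x,W)=|P_W^\perp x|$. An \emph{operation} is an arithmetic operation, comparison, square root or logarithm on real numbers, or a draw of a uniform random variable.

\section{Model and identification}\label{secM}

\subsection{The smoothed model}

Fix $q\ge2$, $\varepsilon\in(0,1)$, $\phi\ge1$ and $\alpha>0$. These four numbers are known to the analyst. A \emph{constant} is a number that depends only on them.

\begin{assumption}[Smoothed components]\label{ass}
The number of components satisfies $M\le q^{(1-\varepsilon)K}$. The weights are non-random and satisfy $\pi_m\ge e^{-\alpha K}$. The vectors $\theta_m^k$, $m\in[M]$, $k\in[K]$, are independent, and each has a density at most $\phi$ with respect to the uniform distribution on $\Delta$.
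\end{assumption}

The $MK$ densities are unknown and need not be related to one another. The components are drawn once, and the sample is then drawn from \eqref{mix}.

\begin{remark}
Let $\bar\theta_m^k$ be arbitrary, and let $\theta_m^k=(1-r)\bar\theta_m^k+rU_m^k$ with $U_m^k$ independent and uniform on $\Delta$. Then the density condition holds with $\phi=r^{1-q}$. The case $\phi=1$ gives statements about all but an exponentially small fraction of the parameter space. For continuous variables, the assumption concerns only the probabilities of $q$ fixed cells, and leaves the component distributions unrestricted within cells.
\end{remark}

Smoothing is used through the next two propositions. For $\theta,t\in\Delta^j$ define the metric
\[
\rho(\theta,t)^2=\sum_{k=1}^j\left|\frac{\theta^k}{|\theta^k|}-\frac{t^k}{|t^k|}\right|^2 .
\]

\begin{proposition}\label{small}
There is a constant $C_0\ge1$ with the following properties. Let $\theta^1,\dots,\theta^j$ be independent with densities at most $\phi$, and let $a=\theta^1\otimes\dots\otimes\theta^j$.
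\begin{enumerate}
\item[(a)] For every nonzero linear map $F$ into a Euclidean space, $\EE|Fa|^{-1/2}\le C_0^j|F|^{-1/2}$.
\item[(b)] For every proper subspace $W$ and $r>0$, $\PP(\dist(a,W)\le r)\le C_0^jr^{1/2}$.
\item[(c)] For every $t\in\Delta^j$ and $r>0$, $\PP(\rho(\theta,t)^2\le r)\le\big(C_0(r/j)^{1/4}\big)^j$.
\end{enumerate}
\end{proposition}

The second proposition underlies a test of whether a signal comes from a single class. For a Euclidean space $H$ and $z=(z_0,z_1,z_2,z_{12})\in H^4$, let $d(z)$ be the distance from $z$ to the closed cone
\[
\{(w,\,c_1w,\,c_2w,\,c_1c_2w):\ w\in H,\ c_1,c_2\in[0,1]\}.
\]
Define also the more easily computed quantity $F(z)=z_0\otimes z_{12}-z_1\otimes z_2$, which vanishes on this cone.

\begin{proposition}\label{test}
There is a constant $C_1\ge1$ with the following property. Let $\theta^1,\theta^2$ be as in Proposition \ref{small}, and put $c_i=\theta^i(1)$. For all $y\in H^4$ and $u\in H$,
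\[
\EE\,d\big(y+(u,c_1u,c_2u,c_1c_2u)\big)^{-1/2}\le C_1\max\{d(y),\min(|u|,|y|)\}^{-1/2}.
\]
\end{proposition}

Thus adding a smoothed class to an independent signal does not, on average, bring that signal much closer to the cone. If both are large, their sum is unlikely to be close to the cone.

\subsection{Connection to the approach of Kwon and Mbakop}

For $J\subset[K]$, let $T_J$ be the matrix of joint probabilities of $(X^k)_{k\in J}$ and $(X^k)_{k\notin J}$. The most general estimand of \cite{KM} is $\max_J\operatorname{rank}(T_J)$. Their kernel regularization preserves this rank, and the further partitioning in \cite{KS} can only lower it.

\begin{proposition}\label{ceil}
Every distribution on $[q]^K$ satisfies $\max_J\operatorname{rank}(T_J)\le q^{\lfloor K/2\rfloor}$, and has a representation \eqref{mix} with at most $q^{K-1}$ components.
\end{proposition}

The first statement shows that rank estimators fail when $M>q^{K/2}$, whatever the sample size. The second shows that the exponent $1-\varepsilon$ in Assumption \ref{ass} cannot be raised to $1$, since $M$ would then cease to be the minimal number of components.

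The estimator below also works with a matrix of joint probabilities, but a very unbalanced one, whose rank is far below $M$. It compensates by using the product structure within each group of variables, which the rank ignores.

\section{Estimation}\label{secE}

\begin{theorem}\label{main}
There are constants $C$ and $K_0$ such that the following holds for $K\ge K_0$. Under Assumption \ref{ass}, the estimator constructed below uses $N_0\le q^{CK}$ observations and at most $q^{CK}$ operations. With probability at least $1-e^{-2K}$ it returns $\widehat M=M$, together with estimates that satisfy, after relabelling,
\begin{equation}\label{acc}
\max_m|\hat\pi_m-\pi_m|\le e^{-(\alpha+1)K},\qquad
\max_{m,k}|\hat\theta_m^k-\theta_m^k|_1\le e^{-(\alpha+1)K}.
\end{equation}
The probability is over the components, the sample and the internal randomization.
\end{theorem}

Since $\alpha$ may be increased freely, any accuracy that is inverse polynomial in $q^K$ is available.

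\begin{corollary}\label{cor}
(a) In the setting of Theorem \ref{main}, split a sample of size $N$ into $\lfloor N/N_0\rfloor$ parts of size $N_0$, and let $\widehat M_N$ be the most frequent value of $\widehat M$. For all components outside a set of probability $e^{-K}$, and all $N\ge N_0$,
\[
\PP\big(\widehat M_N\ne M\mid(\theta_m^k)\big)\le(2e^{-K/2})^{\lfloor N/N_0\rfloor}.
\]
(b) Let the components be smoothed as in Assumption \ref{ass}. Suppose that $M\le\bar M$ for a known $\bar M\ge2$, that $\pi_m\ge\bar M^{-\alpha/\log q}$, and that $K\ge\max\{K_0,(1-\varepsilon)^{-1}\log_q\bar M\}$. Then $M$ can be found with probability at least $1-\bar M^{-2/\log q}$ from $\bar M^{O(1)}$ observations in $\bar M^{O(1)}$ operations.
\end{corollary}

We first describe the idea. The variables are split into a large block $A$, a small block $B$, and a block $D$ of bounded size. The search builds a subspace $W$ that approximates the component distributions on $A$ with increasing accuracy, and examines the table modulo $W$. The block $B$ serves as a filter that separates one class from the others, and $D$ is used to test whether the separation has succeeded.

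The filter works for class $m$ if $W$ is independent of that class. But $W$ is computed from the table, which depends on all the classes. We therefore randomize the moves in such a way that, until class $m$ is found, the search behaves almost as if that class were absent. The search may also record many false candidates. Each true class, however, is nearly independent of everything recorded before it. This is what allows the false candidates to be deleted in reverse order.

\subsection{Choice of the tuning constants}\label{secT}

Put $R=(eq)^K$ and $\beta=R^{-16}$. Choose the following constants, in this order.
\begin{enumerate}
\item[(T1)] $\gamma\in(0,\varepsilon/4]$ with $\big(C_0(32\gamma/\varepsilon)^{1/4}\big)^{\varepsilon/4}\le(eq)^{-16}$. Put $\eta=\gamma/30$ and $G=e^{\eta K}$.
\item[(T2)] An integer $L$ with $C_0^K(G^{-L}e^{\alpha K}q^K)^{1/2}\le\beta$.
\item[(T3)] An integer $s$ with $G^s\ge R^3G^{2L}e^{\alpha K}$.
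\item[(T4)] $\kappa\in(0,1/2)$ with $(eq/\kappa)^\kappa\le e^\eta$, then $\delta\in(0,1)$ with $2\delta^\kappa\le e^{-\eta s}$, and a finite grid $\cG\subset\Delta$. The grid is so fine that each point of $\Delta$ is within $\ell_1$ distance $\delta$ of its nearest grid point, and the cosine of the angle between the two is at least $e^{-\eta}$.
\item[(T5)] An integer $p$ with $3(\#\cG)^KG^{-p/4}\le\beta$ for all $K\ge1$.
\end{enumerate}
Throughout, $K\ge K_0$ is so large that each polynomial in $K$ that occurs below is smaller than each positive power of $G$ with which it is compared.

Partition $[K]$ into $A,B,D$, where $\#B=\lceil\varepsilon K/4\rceil$ and $D$ consists of $p$ disjoint pairs $\{k_j,l_j\}$. Then $\#A\ge(1-\varepsilon/2)K+1$. Define
\[
a(\theta)=\bigotimes_{k\in A}\theta^k,\qquad b(t)=\bigotimes_{k\in B}\frac{t^k}{|t^k|},
\]
\[
a_m=a(\theta_m),\qquad b_m=b(\theta_m),\qquad x_m=\pi_m\Big(\prod_{k\in B}|\theta_m^k|\Big)a_m .
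\]
Note that $|b_m|=1$ and $|x_m|\le1$. Let $\cS$ consist of $\emptyset$ and the sets $\{k_j\},\{l_j\},\{k_j,l_j\}$. For $S\in\cS$, let $Y^S$ be the matrix with entries $P(X^A=\cdot\,,X^B=\cdot\,,X^k=1\text{ for }k\in S)$. By \eqref{mix},
\begin{equation}\label{Y}
Y^S=\sum_mc_m^S\,x_mb_m^{\top},\qquad c_m^S=\prod_{k\in S}\theta_m^k(1).
\end{equation}

A \emph{$j$-modification} of $\theta\in\Delta^A$ is a tensor obtained from $a(\theta)$ by replacing at most $j$ factors by vertices of $\Delta$. Let $\cT_j(\theta)$ be the span of the $j$-modifications. For $g\in\cG^A$ put $V_g=\cT_{\lfloor\kappa K\rfloor}(g)$. Finally, let $E^k_{iv}$ act as $e_ie_v^\top$ on the factor $k\in A$ and as the identity on the other factors. Let $\cE$ consist of these operators and the identity $\Id$.

\subsection{Computation of the list of candidates}\label{secS}

The state of the search is a level $\ell$, a subspace $W$ of $\bigotimes_{k\in A}\RR^q$, and an ordered list $\cL$ of points of $\Delta^A$. Initially $\ell=0$, $W=\{0\}$ and $\cL$ is empty.

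In a given state, let $\Pi_g$ be the orthogonal projection onto $P_W^\perp V_g$. For $g\in\cG^A$ and $t\in\cG^B$, form the stacked matrix and the vector
\[
Z_g=G^\ell\,(\Pi_gEY^S)_{S\in\cS,\,E\in\cE},\qquad z=z_{gt}=Z_g\,b(t).
\]
Denote the blocks of $z$ by $z^{S,E}$, and put $z^S=(z^{S,E})_{E\in\cE}$. Let
\[
\amp(z)=\min\{G^{-3},\max\{G^{-4},|z^{\emptyset,\Id}|\}\},\qquad
d_j(z)=d\big(z^\emptyset,z^{\{k_j\}},z^{\{l_j\}},z^{\{k_j,l_j\}}\big).
\]
One of the following moves is drawn, with probability proportional to its weight.

\medskip\noindent\textbf{Clear $g$}, with weight $\big(G^{-2}\max\{|Z_g|,G\}\big)^p$. Replace $W$ by $W+V_g$.

\medskip\noindent\textbf{Read $(g,t)$}, with weight $\big(G^3\amp(z)\big)^p\prod_{j=1}^p\min\{1,G^{-9}/d_j(z)\}^{1/2}$. Draw independent standard Laplace variables $\xi_{kv}$ and put
\[
y_{kv}=\Big(\sum_{i\in[q]}|z^{\emptyset,E^k_{iv}}|^2\Big)^{1/2}+G^{-8}\xi_{kv},\qquad k\in A,\ v\in[q].
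\]
Let $\vartheta^k\in\Delta$ be proportional to the positive part of $(y_{kv})_v$, or uniform if that part is zero. Append $\vartheta$ to $\cL$, and replace $W$ by $W+V_g+\cT_s(\vartheta)$.

\medskip\noindent\textbf{Advance}, with weight $G^{-p/2}$. Replace $W$ by $\sum_{E\in\cE}EW$, and $\ell$ by $\ell+1$.

\medskip
The search ends when $\ell=L$, or after $T=\lfloor G^{18}q^{(1-\varepsilon)K}\rfloor$ moves. The estimator runs it with the empirical versions of the matrices $Y^S$.

Call $\vartheta$ \emph{accurate for $m$} if $|\vartheta^k-\theta_m^k|_1\le G^{-2}$ for all $k\in A$. Put
\[
\cU_m=\sum_{m'\ne m}\cT_{2s}(\theta_{m'}).
\]
The next proposition is the main step.

\begin{proposition}\label{search}
Run the search with the exact matrices \eqref{Y}. With probability at least $1-R^{-2}$, for every $m$ the list contains an entry that is accurate for $m$ and such that the subspace $W$, just before this entry was appended, satisfies
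\begin{equation}\label{fresh}
\dist(x_m,W+\cU_m)>G^{-L}.
\end{equation}
\end{proposition}

\subsection{Computation of $\widehat M$ and of the parameters}\label{secD}

For a list $\cL'$, let $\Gamma$ be the matrix whose columns are the $s$-modifications of its entries. Define the ridge norm
\[
\|x\|_{\cL'}^2=\min_c\big(|x-\Gamma c|^2+G^{-2s}|c|^2\big)=x^\top(\Id+G^{2s}\Gamma\Gamma^\top)^{-1}x\ \le\ |x|^2 .
\]

\begin{proposition}\label{ridge}
Let $\cL'$ have at most $T$ entries.
\begin{enumerate}
\item[(a)] If some entry is accurate for $m$, then $\|a_m\|_{\cL'}\le3G^{-s}$.
\item[(b)] Let $W$ be a subspace. If every entry $\vartheta$ either satisfies $\cT_s(\vartheta)\subset W$ or is accurate for some $m'\ne m$, then $\dist(x,W+\cU_m)\le R\|x\|_{\cL'}$ for all $x$.
\end{enumerate}
\end{proposition}

Let $\hat P_A$ be the empirical distribution of $X^A$. Go through the list once, from the last entry to the first. Delete the current entry if the list $\cL'$ that would remain satisfies
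\begin{equation}\label{del}
\|\hat P_A\|_{\cL'}\le4G^{-s}.
\end{equation}
\emph{The estimator $\widehat M$ is the number of entries that survive.}

To estimate $\theta_m^k$, for a surviving entry $m$ and any $k\in[K]$, let $A'=A\setminus\{k\}$. Form the ridge norm of the other surviving entries, restricted to $A'$. Take $\hat\theta_m^k(v)$ proportional to the norm of the empirical version of $P(X^{A'}=\cdot\,,X^k=v)$. The weights $\hat\pi_m$ are the least squares coefficients of $\hat P_A$ on the vectors $a(\hat\theta_m)$.

\section{Conclusion}\label{secC}

Linear independence on two groups of variables is not needed to estimate the number of mixture components efficiently. For smoothed components and a fixed number of categories, the number of classes that can be counted with polynomial resources has the same exponent as the number that can be identified.

Three questions remain open. The constants are far too large for applications, and we report no simulations; a practical version would be valuable. The exceptional set of components has exponentially small probability, but we do not show that it can be taken to be null. Finally, the search uses a grid over single components, which has polynomial size only because $q$ is fixed. The theorem therefore says nothing about a fixed number of variables with many categories, which is the regime of \cite{We}.

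\section{Proofs}\label{secP}

\subsection{Proofs of the results of Section \ref{secM}}

\begin{proof}[Proof of Proposition \ref{small}]
Let $h\in\RR^q$ be a unit vector. The affine function $\langle h,\cdot\rangle$ has absolute value at least $q^{-1/2}$ at some vertex of $\Delta$. Either its absolute value is at least $q^{-1/2}/2$ on all of $\Delta$, or its gradient along $\Delta$ is bounded below in terms of $q$. In both cases $\PP(|\langle h,\theta^1\rangle|\le r)\le C_q\phi r$ for all $r$. Hence $\EE|\langle h,\theta^1\rangle|^{-1/2}$ is bounded by a constant.

View $F$ as a matrix with $q$ columns, indexed by the first factor, and let $h$ be its leading right singular vector. Inserting $\theta^1$ leaves a map of the other factors with norm at least $q^{-1/2}|F|\,|\langle h,\theta^1\rangle|$. Induction on $j$ gives (a).

For (b), apply (a) and Markov's inequality to a unit functional that vanishes on $W$.

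For (c), take unit vectors $h_k\perp t^k$. Since $|\theta^k|\le1$, the $k$th term of $\rho^2$ is at least $\langle h_k,\theta^k\rangle^2$. By the inequality of arithmetic and geometric means, $\rho^2\le r$ implies $\prod_k|\langle h_k,\theta^k\rangle|\le(r/j)^{j/2}$. Apply (a) to $\bigotimes_kh_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
Let $z=y+(u,c_1u,c_2u,c_1c_2u)$, so that $|z-y|\le2|u|$. If $d(y)\ge4|u|$, then $d(z)\ge d(y)/2$ and the claim follows. Assume that $d(y)<4|u|$. Since also $d(y)\le|y|$, it suffices to bound the expectation by a constant times $\min(|u|,|y|)^{-1/2}$, and we may assume $y\ne0$.

If $z'$ is a nearest point of the cone, then $|z'|\le2|z|$ and $|F(z)|=|F(z)-F(z')|\le3|z|d(z)$. Therefore
\begin{equation}\label{dF}
d(z)\ge\frac{|F(z)|}{3(|y|+2|u|)} .
\end{equation}
Expanding,
\[
F(z)=\big[(y_0+u)\otimes y_{12}-y_1\otimes y_2\big]-c_1\,u\otimes y_2-c_2\,y_1\otimes u+c_1c_2\,y_0\otimes u .
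\]
We claim that one of the four coefficients has norm at least $|u||y|/101$. Let $\nu=\max(|y_0|,|y_1|,|y_2|)$. If $\nu\ge|y_{12}|/100$, one of the last three coefficients will do. Otherwise, since $|z'_{12}|\le|z'_0|$ at every point $z'$ of the cone, we have $d(y)\ge(|y_{12}|-|y_0|)/\sqrt2\ge|y_{12}|/2$. Thus $|u|>|y_{12}|/8>12\nu$. The first coefficient then has norm at least $(|u|-\nu)|y_{12}|-\nu^2\ge|u||y_{12}|/2$, which proves the claim.

Because the entries of $\theta^i$ sum to one, $F(z)$ is a linear function of $\theta^1\otimes\theta^2$. Evaluation at the vertices shows that this linear map has norm at least $|u||y|/404$. Proposition \ref{small}(a) and \eqref{dF} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ceil}]
The matrix $T_J$ has $q^{\#J}$ rows and $q^{K-\#J}$ columns. For the second statement, take $(X^1,\dots,X^{K-1})$ as the latent class.
\end{proof}

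\subsection{Approximation by modifications}

Let $\theta,\theta'\in\Delta^A$ satisfy $|\theta^k-\theta'^k|_1\le r\le1$ for all $k$. Expand $a(\theta)=\bigotimes_k(\theta'^k+(\theta^k-\theta'^k))$. The terms with at most $j$ differences form a combination of $j$-modifications of $\theta'$, with coefficients of $\ell_1$ norm at most $(1+r)^K$. The other terms have total norm at most $\sum_{i>j}\binom Kir^i$. This gives three facts.
\begin{enumerate}
\item[(F1)] If $g$ is the grid point nearest to $\theta$, then $\dist(a(\theta),V_g)\le2^K\delta^{\kappa K}\le G^{-s}$.
\item[(F2)] If $\vartheta$ is accurate for $m$, then $a_m$ is within $G^{-s}$ of a combination of $s$-modifications of $\vartheta$ whose coefficients have $\ell_1$ norm at most $2$.
\item[(F3)] If $\vartheta$ is accurate for $m$, then each $s$-modification of $\vartheta$ is within $G^{-s}$ of $\cT_{2s}(\theta_m)$.
\end{enumerate}
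For (F3), expand only the factors that were not replaced.

A point has at most $(qK+1)^j$ modifications of order $j$, and $\dim V_g\le(eq/\kappa)^{\kappa K}\le G$. Each of the at most $L$ advances multiplies $\dim W$ by at most $\#\cE$. So, whatever the input matrices are, every state of the search satisfies
\begin{equation}\label{dim}
\dim(W+\cU_m)\le G^{20}q^{(1-\varepsilon)K}<q^{\#A-1}.
\end{equation}
The last inequality holds because $20\eta\le\varepsilon/6<(\varepsilon/2)\log q$.

\begin{proof}[Proof of Proposition \ref{ridge}]
Part (a) follows from (F2). For (b), write $x=\Gamma c+e$ with $|e|\le\|x\|_{\cL'}$ and $|c|\le G^s\|x\|_{\cL'}$. The matrix $\Gamma$ has at most $T(qK+1)^s\le q^K$ columns. By (F3), each of them is within $G^{-s}$ of $W+\cU_m$. Hence $\dist(x,W+\cU_m)\le(1+q^{K/2})\|x\|_{\cL'}$.
\end{proof}

\subsection{The search does not depend on a class that it has not found}

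Fix $m$, and condition on the parameters of all the other classes. A \emph{history} is a finite sequence of moves, where a read includes its numbers $y_{kv}$. A history determines the state. Let $\PP$ be the joint law of $\theta_m$ and the history.

Let $\QQ$ be their joint law when the search is run instead on the matrices $\tilde Y^S=Y^S-c_m^Sx_mb_m^\top$. Under $\QQ$, the history is independent of $\theta_m$. A tilde denotes a quantity computed from the $\tilde Y^S$ in the same state. With $u_g=G^\ell(\Pi_gEx_m)_{E\in\cE}$, we have
\begin{equation}\label{diff}
z^S_{gt}=\tilde z^S_{gt}+c_m^S\langle b(t),b_m\rangle u_g,\qquad |Z_g-\tilde Z_g|\le(\#\cS)^{1/2}|u_g| .
\end{equation}

Two points of $\Delta^B$ are \emph{near} if $\rho^2\le2\gamma K$. Since $0\le\langle b(t),b(t')\rangle\le e^{-\rho(t,t')^2/2}$, points that are not near satisfy
\begin{equation}\label{far}
0\le\langle b(t),b(t')\rangle\le G^{-30}.
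\end{equation}
By Proposition \ref{small}(c) and (T1), for every fixed $t$,
\begin{equation}\label{rare}
\PP\big(\rho(\theta_m^B,t)^2\le8\gamma K\big)\le\beta .
\end{equation}
A read $(g,t)$ is \emph{near} if $t$ is near $\theta_m^B$. It is \emph{pure} if $|\tilde z_{gt}^\emptyset|\le G^{-7}$, and \emph{impure} otherwise. In a given state, purity does not depend on $\theta_m$.

A history is \emph{quiet} if it contains no near read and, just before each of its advances from a level $\ell$,
\begin{equation}\label{inv}
\dist(x_m,W)\le G^{-\ell-1}.
\end{equation}
An advance replaces $W$ by a space that contains each $EW$, and the operators in $\cE$ are contractions. Therefore, throughout each level $\ell$ of a quiet history, $\dist(Ex_m,W)\le G^{-\ell}$ for all $E\in\cE$. At level $0$ this holds because $|x_m|\le1$.

The projections $\Pi_g$ of the successive clears and reads of one level have mutually orthogonal ranges, because each such move adds $V_g$ to $W$. These ranges are also orthogonal to the space $W$ with which the level began. By Bessel's inequality, in a quiet history,
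\begin{equation}\label{bessel}
|u_g|^2\le\#\cE\quad\text{for all }g,\qquad\qquad
\sum_{\text{clears and reads of one level}}|u_g|^2\le\#\cE .
\end{equation}

\begin{lemma}\label{change}
Let $\mathcal B$ be a set of pairs $(\theta_m,h)$ in which $h$ is a quiet history of length $n$. Then
\[
\PP(\mathcal B)^2\le2\big(\QQ(\mathcal B)+T\beta\big).
\]
\end{lemma}

\begin{proof}
Let $\QQ'$ be obtained from $\QQ$ by conditioning each successive move, given $\theta_m$ and the past, not to be a near read. The two processes can be coupled to agree until $\QQ$ makes a near read. By independence and \eqref{rare}, this happens with probability at most $T\beta$. So $\QQ'(\mathcal B)\le\QQ(\mathcal B)+T\beta$.

Consider a quiet history and a next move that is not a near read. Let $\lambda$ be the logarithm of the ratio of its weight under $Y$ to its weight under $\tilde Y$. For a read, we include the density of $(y_{kv})$ in the weight. For an advance, $\lambda=0$. The log weight of a clear is a $(p/G)$-Lipschitz function of $Z_g$. The log weight of a read is a Lipschitz function of $z$, with constant at most
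\begin{equation}\label{lip}
pG^4+pG^9+(qK)^{1/2}G^8\le G^{10}.
\end{equation}
By \eqref{diff} and \eqref{far}, $|\lambda|\le G^{-1/2}|u_g|$ for both clears and reads.

Let $\lambda_i$ be the value for the $i$th move, and set $\lambda_i=0$ if the preceding history is not quiet or has ended. By \eqref{bessel}, $\QQ'$-almost surely,
\[
\sum_i\lambda_i^2\le L\,\#\cE/G\le1/16 .
\]
Write $\EE'_i$ for the expectation under $\QQ'$ given $\theta_m$ and the first $i-1$ moves, and put
\[
\Lambda=\prod_{i\le n}\frac{e^{\lambda_i}}{\EE'_ie^{\lambda_i}} .
\]
Near reads can only increase the normalizing sums under $\PP$. So on quiet histories the density of $\PP$ with respect to $\QQ'$ is at most $\Lambda$.

For $|\lambda|\le1/4$ we have $e^{2\lambda-4\lambda^2}\le1+2\lambda$, while Jensen's inequality gives $(\EE'_ie^{\lambda_i})^2\ge1+2\EE'_i\lambda_i$. Successive conditioning shows that $\Lambda^2\exp(-4\sum_{i\le n}\lambda_i^2)$ has $\QQ'$-expectation at most one. Hence $\EE_{\QQ'}\Lambda^2\le e^{1/4}\le2$. The Cauchy--Schwarz inequality gives $\PP(\mathcal B)^2\le2\QQ'(\mathcal B)$.
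\end{proof}

Let $g_m$ be the grid point nearest to $\theta_m^A$. Let $\tilde\Omega$ be the total weight of all moves under $\tilde Y$. Call a history \emph{exceptional} if its state satisfies one of the following conditions, of which only the first applies once the search has ended.
\begin{enumerate}
\item[(X1)] $\dist(x_m,W+\cU_m)\le G^{-L}$.
\item[(X2)] $|\tilde Z_{g_m}|\le G^4$, and $|\tilde z_{g_mt}|>G^{-9}$ for some grid point $t$ near $\theta_m^B$.
\item[(X3)] The near reads have total weight more than $\tilde\Omega/2$ under $\tilde Y$.
\item[(X4)] The impure near reads have total weight more than $\beta^{1/2}\tilde\Omega$ under $Y$.
\end{enumerate}

\begin{lemma}\label{exc}
There is a constant $C_2$ such that, for each $n$, the following event has $\PP$-probability at most $C_2\beta^{1/4}$: the history of length $n$ is quiet, and it is either exceptional or followed by an impure near read.
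\end{lemma}

\begin{proof}
We first fix a history and bound the probability of each condition when $\theta_m$ is drawn independently of it, as it is under $\QQ$.

\emph{Condition (X1).} The subspace is proper by \eqref{dim}, and $x_m$ is $a_m$ times a number that is at least $e^{-\alpha K}q^{-K}$. By Proposition \ref{small}(b) and (T2), the probability is at most $\beta$.

\emph{Condition (X2).} Condition also on $\theta_m^A$, and suppose that $|\tilde Z_{g_m}|\le G^4$. Among the grid points $t$ with $|\tilde Z_{g_m}b(t)|>G^{-9}$, choose a maximal set in which no two are near. Suppose that it contains $n'=\lceil G^{30}\rceil$ points. By \eqref{far}, the Gram matrix of their vectors $b(t)$ has operator norm at most $2$. Thus $n'G^{-18}\le2|\tilde Z_{g_m}|^2\le2G^8$, which is false. So the set has at most $G^{30}$ points. By the triangle inequality, (X2) implies $\rho(\theta_m^B,t)^2\le8\gamma K$ for one of them. By \eqref{rare}, the probability is at most $G^{30}\beta$.

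\emph{Condition (X3).} By \eqref{rare} and Markov's inequality, the probability is at most $2\beta$.

\emph{Condition (X4).} Consider an impure read $(g,t)$, with weights $w$ and $\tilde w$ under $Y$ and $\tilde Y$. Condition on $\theta_m^A$ and $\theta_m^B$. This fixes $u=\langle b(t),b_m\rangle u_g$, fixes $\amp(z)$, and determines whether the read is near. The variables $d_1(z),\dots,d_p(z)$ are then independent. By \eqref{diff}, Proposition \ref{test} and $|\tilde z^\emptyset|>G^{-7}$,
\[
\EE\,d_j(z)^{-1/2}\le C_1\max\{d_j(\tilde z),\min(|u|,G^{-7})\}^{-1/2}.
\]
If $|u|\le G^{-4}$, then $\amp(z)\le2\amp(\tilde z)$, and so $\EE w\le(2C_1)^p\tilde w$. If $|u|>G^{-4}$, then each of the $p$ test factors has expectation at most $C_1/G$, and so $\EE w\le(C_1/G)^p$. Each read is near with probability at most $\beta$. The expected total weight of the impure near reads is therefore at most
\[
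\beta\big((2C_1)^p\tilde\Omega+(\#\cG)^KC_1^pG^{-p}\big)\le2(2C_1)^p\beta\,\tilde\Omega ,
\]
by (T5) and $\tilde\Omega\ge G^{-p/2}$. So (X4) has probability at most $2(2C_1)^p\beta^{1/2}$.

Since $G^{30}\le R$ and $T\le R$, Lemma \ref{change} shows that the history of length $n$ is quiet and exceptional with $\PP$-probability $O(\beta^{1/4})$.

Suppose now that it is quiet and not exceptional. By the bound $|\lambda|\le1/4$ and the failure of (X3), the total weight under $Y$ is at least $e^{-1/4}\tilde\Omega/2$. Since (X4) fails, the next move is an impure near read with probability at most $3\beta^{1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{search}}

Call a move \emph{regular} if its weight is at least $G^{-p/4}$ times the largest available weight. There are at most $3(\#\cG)^K$ available moves. By (T5), each move made is regular with probability at least $1-\beta$. Consider the event on which
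\begin{itemize}
\item all moves are regular;
\item all the Laplace variables are at most $G$ in absolute value;
\item the event of Lemma \ref{exc} fails for every $m\le M$ and every $n\le T$.
\end{itemize}
Its complement has probability at most $T\beta+TqKe^{-G}+C_2q^{2K}R^{-4}\le R^{-2}$. We work on this event.

The advance is always available, so a regular move has weight at least $G^{-3p/4}>G^{-p}$. From the form of the weights,
\begin{equation}\label{reg}
\text{each clear made has }|Z_g|>G,\qquad\text{each read made has }|z^{\emptyset,\Id}|>G^{-4}.
\end{equation}

\emph{Step 1: a near read that follows a quiet history is accurate for $m$.}
Such a read is pure. Put $u=\langle b(t),b_m\rangle u_g$, with blocks $u^E$. Then $|z^\emptyset-u|\le G^{-7}$, and $|u^{\Id}|\ge G^{-4}/2$ by \eqref{reg}.

The tensor $E^k_{iv}x_m$ equals $\theta_m^k(v)$ times the tensor obtained from $x_m$ by replacing its $k$th factor with $e_i$. So there are vectors $w_{ki}$ such that
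\[
u^{E^k_{iv}}=\theta_m^k(v)\,w_{ki},\qquad u^{\Id}=\sum_i\theta_m^k(i)\,w_{ki}.
\]
It follows that $\omega_k=(\sum_i|w_{ki}|^2)^{1/2}\ge G^{-4}/2$, and that $|y_{kv}-\omega_k\theta_m^k(v)|\le2G^{-7}$. For $y\ge0$, $y\ne0$, $\theta\in\Delta$ and $\omega>0$ we have
\begin{equation}\label{norm}
\big|\,y/|y|_1-\theta\,\big|_1\le2|y-\omega\theta|_1/\omega .
\end{equation}
Hence $|\vartheta^k-\theta_m^k|_1\le8qG^{-3}\le G^{-2}$.

\emph{Step 2: \eqref{inv} holds for every $m$ before every advance.}
Fix $m$ and argue by induction over the advances. Suppose first that a near read has already occurred. The first one followed a quiet history, so it was accurate. By (F2), $\dist(x_m,W)\le G^{-s}$ from then on, which implies \eqref{inv}.

Otherwise the current history is quiet, and hence not exceptional. Suppose that $\dist(x_m,W)>G^{-\ell-1}$. We exhibit a move of weight at least one, which contradicts the regularity of the advance.

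If $|\tilde Z_{g_m}|>G^4$, then $|Z_{g_m}|\ge G^2$ by \eqref{diff} and \eqref{bessel}, and clearing $g_m$ has weight at least one.

If $|\tilde Z_{g_m}|\le G^4$, let $t$ be the grid point nearest to $\theta_m^B$. By (T4), $\langle b(t),b_m\rangle\ge G^{-1}$, so $t$ is near $\theta_m^B$ by \eqref{far}. Since (X2) fails, $|\tilde z_{g_mt}|\le G^{-9}$. By \eqref{diff}, $d_j(z_{g_mt})\le G^{-9}$ for all $j$. By (F1),
\[
G^\ell|\Pi_{g_m}x_m|\ge G^\ell\big(\dist(x_m,W)-G^{-s}\big)\ge G^{-1}/2 .
\]
Thus $|z^{\emptyset,\Id}_{g_mt}|\ge G^{-2}/2-G^{-9}\ge G^{-3}$, and reading $(g_m,t)$ has weight one.

\emph{Step 3: the search reaches level $L$.}
Fix a level $\ell$. By Step 2, the vectors $v_{Em}=G^\ell P_W^\perp Ex_m$ have norm at most one throughout this level, for all $E$ and $m$. Put
\[
H_{SE}=G^\ell P_W^\perp EY^S=\sum_mc_m^Sv_{Em}b_m^\top,\qquad
\Phi=\sum_{S,E}|H_{SE}|^2,\qquad\mu=\max_g|Z_g| .
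\]
Then $|H_{SE}|\le M$. Each $Ex_m$ equals some $a(\theta)$, $\theta\in\Delta^A$, times a number in $[0,1]$. By (F1), $v_{Em}$ is within $G^{L-s}\le1/M$ of the range of some $\Pi_g$. Therefore $|\langle H_{SE}b_m,v_{Em}\rangle|\le\mu+1$, and
\[
\Phi=\sum_{S,E,m}c_m^S\langle H_{SE}b_m,v_{Em}\rangle\le GM(\mu+1).
\]

Every clear or read that is made has $|Z_g|\ge G^{-8}(\mu+1)$. For $\mu<G^3$ this follows from \eqref{reg}. For $\mu\ge G^3$ the largest weight is $(\mu/G^2)^p\ge G^p$. Reads have weight at most one, so a regular move is then a clear with $|Z_g|\ge G^{-1/4}\mu$.

Such a move lowers $\Phi$ by at least $|Z_g|^2$, and hence by at least
\[
\max\big\{G^{-16},\ \Phi^2/(G^{18}M^2)\big\}.
\]
The second bound shows that $1/\Phi$ grows by at least $G^{-18}M^{-2}$ per move. So $\Phi\le GM$ after $\lceil G^{17}M\rceil$ moves. By the first bound, at most $G^{17}M$ further clears and reads can follow. A level thus has at most $3G^{17}M$ moves, and $3LG^{17}M<T$.

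\emph{Step 4: conclusion.}
Suppose that no read is near for $m$. By Steps 2 and 3, the final history is quiet and has $\dist(x_m,W)\le G^{-L}$. It is then exceptional by (X1), a contradiction. So there is a first near read. By Step 2 it follows a quiet history, and by Step 1 it is accurate. That history does not satisfy (X1), which is \eqref{fresh}. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Sampling and computation.} Put $\sigma=R^{-4}G^{-s-11}$ and $N_0=\lceil R^4\sigma^{-2}\rceil$. Each of the $O(K)$ empirical tables that we use has mean squared Euclidean error at most $1/N_0$. With probability at least $1-R^{-3}$, all these errors are at most $\sigma$.

It suffices to compute each $d_j(z)$ to within $\sigma$. This can be done by least squares in $w$ over a grid of values of $(c_1,c_2)$. The grid needs $e^{O(K)}$ points, since $|z|\le G^{L+1}$.

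By \eqref{lip}, in any state, the errors just described change each log weight (including the density of a read) by at most $G^{L+11}\sigma$. The laws of the histories with empirical and with exact matrices are therefore within total variation $2TG^{L+11}\sigma\le R^{-3}$. So, with probability at least $1-R^{-2}-2R^{-3}$, the tables are accurate to $\sigma$ and the conclusion of Proposition \ref{search} holds. We work on this event.

There are $e^{O(K)}$ moves, each with $e^{O(K)}$ options, and all matrices have dimension $e^{O(K)}$. The same is true of the computations in Section \ref{secD}. This gives the bound on the number of operations.

\emph{The number of components.} For each $m$, select an entry as in Proposition \ref{search}, and call it the principal entry of $m$. These entries are distinct. Indeed, suppose that one entry were accurate for both $m$ and $m'\ne m$. Proposition \ref{ridge}, applied to this single entry, would give $\dist(a_m,\cU_m)\le3RG^{-s}\le G^{-L}$, contrary to \eqref{fresh}.

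We show by backward induction that exactly the principal entries survive. Assume that this is so for the entries after the current one. If the current entry is not principal, then $\cL'$ contains all the principal entries. By Proposition \ref{ridge}(a),
\[
\|\hat P_A\|_{\cL'}\le\sigma+\sum_m\pi_m\|a_m\|_{\cL'}\le4G^{-s},
\]
and the entry is deleted.

Now let the current entry be principal for $m$, and let $W$ be the subspace in \eqref{fresh}. The list $\cL'$ consists of earlier entries $\vartheta$, which satisfy $\cT_s(\vartheta)\subset W$, and of later principal entries of other classes. It contains the principal entry of every $m'\ne m$. If \eqref{del} held, Proposition \ref{ridge}(a) would give $\|\pi_ma_m\|_{\cL'}\le8G^{-s}$. Proposition \ref{ridge}(b) would then give
\[
\dist(x_m,W+\cU_m)\le\dist(\pi_ma_m,W+\cU_m)\le8RG^{-s}\le G^{-L},
\]
contrary to \eqref{fresh}. So the entry survives, and $\widehat M=M$.

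\emph{The parameters.} Fix $m$ and $k$, and let primes denote objects formed on $A'=A\setminus\{k\}$. Proposition \ref{ridge} holds on $A'$ with the same proof, and $\cU'_m$ is a proper subspace by the count in \eqref{dim}. By Proposition \ref{small}(b) and (T2), with probability at least $1-MK\beta$, we have $\dist(\pi_ma'_m,\cU'_m)>G^{-L}$ for all $m$ and $k$.

In the ridge norm of the other surviving entries, $\omega=\|\pi_ma_m'\|\ge G^{-L}/R$, while $\|a'_{m'}\|\le3G^{-s}$ for $m'\ne m$. Since
\[
P(X^{A'}=\cdot\,,X^k=v)=\sum_{m'}\pi_{m'}\theta_{m'}^k(v)\,a'_{m'},
\]
the norm of the empirical version differs from $\omega\theta_m^k(v)$ by at most $4G^{-s}$. By \eqref{norm},
\[
|\hat\theta_m^k-\theta_m^k|_1\le8qRG^{L-s}.
\]

By \eqref{fresh}, each $a_m$ is at distance more than $G^{-L}$ from the span of the others. So the matrix with columns $a_m$ has least singular value at least $G^{-L}M^{-1/2}$. Replacing $a_m$ by $a(\hat\theta_m)$ changes each column by at most $8qKRG^{L-s}$, which by (T3) preserves half of this bound. Hence
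\[
|\hat\pi-\pi|\le2M^{1/2}G^L\big(8qKRG^{L-s}+\sigma\big)\le R^2G^{2L-s}.
\]
Now (T3) gives \eqref{acc}. The total probability of failure is at most $R^{-2}+2R^{-3}+MK\beta\le e^{-2K}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Markov's inequality, for all components outside a set of probability $e^{-K}$, one run fails with conditional probability at most $e^{-K}$. At least half of $n$ independent runs then fail with probability at most $2^ne^{-Kn/2}$. This proves (a). For (b), apply Theorem \ref{main} to the first $\max\{K_0,\lceil(1-\varepsilon)^{-1}\log_q\bar M\rceil\}$ variables.
\end{proof}

\end{document}
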